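\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\pa}{\partial}
\newcommand{\bB}{\overline B}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\hU}{\widehat U}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Large solutions of Hall-MHD with a strong mean field]{Global regularity of large solutions to the Hall-MHD system with a strong mean magnetic field}
\author{Claude}
\date{Autonomous unpublished manuscript}

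\begin{abstract}
We consider the incompressible, viscous and resistive Hall-MHD system in two and three dimensions, on the whole space and on arbitrary flat tori. We first prove that data of any size in $H^2$ generate a unique global smooth solution once the mean magnetic field is strong enough. In two dimensions this refers to the in-plane part of the field. On a three-dimensional torus the mean field has to stay away from finitely many lines, along which the question contains the open $2\frac12$-dimensional problem without a mean field. Next, we show that a strong mean field makes every Leray-Hopf weak solution smooth after any prescribed positive time. No Diophantine or non-resonance condition is imposed. The main ingredient is a trilinear estimate for resonant wave triads which loses only the square root of a logarithm, and which we prove by incidence geometry.
\end{abstract}

\maketitle

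\section{Introduction}

This paper concerns the Hall-magnetohydrodynamic (Hall-MHD) system
\begin{subequations}\label{HMHD}
\begin{align}
&\pa_tu+(u\cdot\nabla)u+\nabla p-\nu\Delta u=(\nabla\times B)\times B,\\
&\pa_tB-\nabla\times(u\times B)-\eta\Delta B+\nabla\times((\nabla\times B)\times B)=0,\\
&\dv u=\dv B=0,
\end{align}
\end{subequations}
with viscosity $\nu>0$ and resistivity $\eta>0$. The domain $D$ is $\R^d$ or a flat torus $\R^d/\mathcal L$, where $d\in\{2,3\}$ and $\mathcal L$ is any lattice of periods. The velocity $u$ and the magnetic field $B$ take values in $\R^3$. For $d=2$ they are independent of $x_3$, which gives the $2\frac12$D system, and we identify $\R^2$ with the plane $x_3=0$. We write
\[
B=\bB+b,\qquad U=(u,b),
\]
where the constant vector $\bB\in\R^3$ is the \emph{mean field}. On a torus, $b$ has mean zero, and so does $u$ after a Galilean transformation.

\begin{definition}
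Let $U_0=(u_0,b_0)\in L^2(D)$ be divergence-free. A \emph{Leray-Hopf weak solution} is a distributional solution of \eqref{HMHD} with data $U_0$ such that $U\in C_w([0,\infty);L^2)$, $\nabla U\in L^2(0,\infty;L^2)$, and
\begin{equation}\label{energy}
\|U(t)\|_{L^2}^2+2\int_{t_0}^t\big(\nu\|\nabla u\|_{L^2}^2+\eta\|\nabla b\|_{L^2}^2\big)\,dt'\le\|U(t_0)\|_{L^2}^2\quad\text{for all }t\ge t_0,
\end{equation}
for $t_0=0$ and for almost every $t_0>0$. We call such $t_0$ \emph{starting times}.
\end{definition}

Global weak solutions were constructed in \cite{ADFL,CDL}. Whether large smooth solutions stay smooth is the central open question for \eqref{HMHD}, and it is open even for $d=2$. The Hall term has as many derivatives as the resistive term, so the natural scale-invariant norm of $B$ is that of $\dot H^{d/2}$. The energy falls short of it by $d/2$ derivatives.

Global regularity is known under smallness conditions \cite{CDL,DT,BKS}, and for special large data \cite{LYZ,Zhang}. Near a uniform field, the electron MHD equations have been studied globally in time for small perturbations \cite{Dai}, and locally in time for large ones \cite{JO}. For general large data, Chae and Wolf \cite{CW} constructed partially regular weak solutions when $d=2$. Jung and Shin \cite{JS}, whose work is our starting point, proved that Leray-Hopf weak solutions on $\R^2$ are smooth after a waiting time that depends on the energy. On $\R^3$ they constructed solutions for which $B+\nabla\times u$ eventually gains regularity.

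We ask whether singularities can occur \emph{before} such a waiting time, and we answer this for a strongly magnetized fluid. Our results are the following:
\begin{enumerate}
\item global regularity for large data in two and three dimensions,
\item an arbitrarily short waiting time for all Leray-Hopf weak solutions,
\item a nearly lossless estimate for resonant triads.
\end{enumerate}

\subsection{Global regularity for large data}
The mean field enters the equations only through $\bB\cdot\nabla$, so some of its directions have no effect. We call $\cZ\subset\R^3$ an \emph{exceptional set} for $D$ if
\begin{itemize}
\item $\cZ$ is the $x_3$-axis, when $d=2$;
\item $\cZ=\{0\}$, when $D=\R^3$;
\item $\cZ$ is a finite union of lines spanned by vectors of $\mathcal L$, when $D=\R^3/\mathcal L$.
\end{itemize}

\begin{theorem}\label{thm:global}
For every $M>0$ there are an exceptional set $\cZ$ and a number $N_0$, depending only on $M,\nu,\eta,D$, with the following property. If
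\[
\|U_0\|_{H^2}\le M\qquad\text{and}\qquad\dist(\bB,\cZ)\ge N_0,
\]
then \eqref{HMHD} has exactly one Leray-Hopf weak solution with data $U_0$. It is smooth for $t>0$, and
\[
U\in C([0,\infty);H^2),\qquad \sup_{t\ge0}\|U(t)\|_{H^2}\le C(M,\nu,\eta,D).
\]
\end{theorem}

The data satisfy no smallness, symmetry or structural condition, and we know of no earlier global regularity theorem for \eqref{HMHD} of this kind. For $d=2$ the hypothesis is just $|(\bB_1,\bB_2)|\ge N_0$, with a threshold that is uniform in the direction. On a three-dimensional torus, the theorem applies to every sufficiently large multiple of any vector that is not parallel to a period.

\subsection{The waiting time for Leray-Hopf weak solutions}
Our second result requires only finite energy.

\begin{theorem}\label{thm:weak}
For all $E,\tau>0$ there are an exceptional set $\cZ$ and a number $N_0$, depending only on $E,\tau,\nu,\eta,D$, with the following property. If $\dist(\bB,\cZ)\ge N_0$, then every Leray-Hopf weak solution with $\|U_0\|_{L^2}^2\le E$ is smooth on $(\tau,\infty)\times D$, and
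\[
\sup_{t\ge\tau}\|U(t)\|_{H^2}\le C(E,\tau,\nu,\eta,D).
\]
\end{theorem}

Thus the waiting time tends to zero as the mean field grows, uniformly over all solutions of bounded energy. This holds in three dimensions as well as in two.

\subsection{Resonant triads}
The mean field generates whistler and ion-cyclotron waves (see \cite{Galtier}). At a wave vector $k\neq0$ their frequencies are $(\bB\cdot k)\Omega$, where $\Omega$ is one of the four roots of
\begin{equation}\label{disp}
(\Omega-\Omega^{-1})^2=|k|^2,\qquad\text{that is,}\qquad\Omega=\tfrac12\big(\pm|k|\pm\sqrt{|k|^2+4}\big).
\end{equation}
We label the roots $\Omega_\alpha(k)$ by the pair of signs $\alpha$. A \emph{triad} is a triple of wave vectors with $k_1+k_2+k_3=0$. It is \emph{resonant} for a unit vector $e$ if $\sum_i(e\cdot k_i)\Omega_{\alpha_i}(k_i)=0$ for some $\alpha_1,\alpha_2,\alpha_3$. On a torus, resonant triads keep exchanging energy however strong the field is.

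The model for our argument is the theorem of Babin, Mahalov and Nicolaenko \cite{BMN} on rapidly rotating fluids; see also \cite{Schochet,CDGG}. There the nonlinearity has one derivative less than the viscous term. One may therefore lose a full power of the frequency on the resonant set, and counting lattice points suffices. The Hall term allows no power loss at all. We prove instead the following estimate, which holds for arbitrary point sets.

\begin{theorem}\label{thm:triads}
Let $e\in\R^3$ be a unit vector and let $S\subset\R^3\setminus\{0\}$ have $n\ge1$ elements. Let $\mathcal R\subset S^3$ be the set of triads that are resonant for $e$ and do not lie in the plane $e^\perp$. Then, for all $f_1,f_2,f_3:S\to[0,\infty)$,
\[
\sum_{(k_1,k_2,k_3)\in\mathcal R}f_1(k_1)f_2(k_2)f_3(k_3)\le C\sqrt{\log(2n)}\,\|f_1\|_{\ell^2}\|f_2\|_{\ell^2}\|f_3\|_{\ell^2},
\]
where $C$ is an absolute constant.
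\end{theorem}

For the sum over all triads, the corresponding factor can be of order $\sqrt n$. So the resonant part of the Hall term misses energy-criticality only by $\sqrt{\log}$, and a slowly growing Fourier weight absorbs this loss.

\begin{remark}
We add some comments on the scope of the results and on the methods.
\begin{enumerate}
\item We do not settle the regularity problem for $\bB=0$, or for a fixed $\bB$ and all data. Our threshold depends on the size of the data, and it is not explicit.
\item The exceptional lines are tied to that problem. If $\bB$ is parallel to a period and the data are invariant in that direction, then $\bB$ drops out and \eqref{HMHD} becomes the $2\frac12$D system with no mean field. Removing such a line for all $M$ would solve that problem on the corresponding two-dimensional torus.
\item Incidence geometry was used for a logarithmically sharp Strichartz estimate by Herr and Kwak \cite{HK}. We rely on the Zarankiewicz bound of Tidor and Yu \cite{TY}, which sharpens that of \cite{FPSSZ}. The absorption of a logarithm is in the spirit of \cite{Tao}. Our capped weights resemble the multipliers of the $I$-method \cite{CKSTT}, and time-dependent Fourier weights go back at least to \cite{FT}.
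\end{enumerate}
\end{remark}

\textbf{Structure of the paper.} Section \ref{sec:reg} derives Theorems \ref{thm:global} and \ref{thm:weak} from Theorem \ref{thm:triads}, which is proved in Section \ref{sec:triads}. Appendix \ref{app} justifies the weighted energy inequality for Leray-Hopf weak solutions.

\section{Regularity under a strong mean field}\label{sec:reg}

We first fix notation. Put
\[
\mu=\min(\nu,\eta),\qquad\la r\ra=\max(1,r),\qquad\ell(r)=(1+\log\la r\ra)^{1/2}.
\]
The measure $dk$ is Lebesgue measure on $\R^d$, or counting measure on the dual lattice. We normalize the Fourier transform so that $\|U\|_{H^s}^2=\int\la|k|\ra^{2s}|\hU|^2dk$. Constants may depend on $\nu,\eta,D$, but never on $\bB$.

Tested against a divergence-free pair $V=(v,c)$, the nonlinear terms of \eqref{HMHD} give $\int q(U,V)\,dx$, where
\[
q(U,V)=(u\otimes u-b\otimes b):\nabla v+(u\times b)\cdot(\nabla\times c)+(b\otimes b):\nabla(\nabla\times c).
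\]
In Fourier variables the system reads
\begin{equation}\label{fourier}
\pa_t\hU=i(\bB\cdot k)\mathcal M(k)\hU+F,\qquad\mathcal M(k)(v,c)=(c,\,v-ik\times c).
\end{equation}
Here $F$ collects the dissipative and nonlinear terms, so that
\begin{equation}\label{F}
|F(t,k)|\le C|k|^2|\hU(t,k)|+C|k|\la|k|\ra\|U(t)\|_{L^2}^2 .
\end{equation}
The operator $ik\times$ is Hermitian, with eigenvalues $\pm|k|$ on $k^\perp$. Hence $\mathcal M(k)$ is Hermitian on divergence-free pairs, and its eigenvalues are the four roots \eqref{disp}.

For a \emph{cap} $K\ge1$ and $0<\epsilon\le1$, we use the following weights $m$ and associated slopes $\kappa$:
\begin{align*}
m_s(r)&=\la\min(r,K)\ra^{2s}, & \kappa(r)&=2s\qquad(s=1,2,\dots),\\
m_*(r)&=\exp\big(\epsilon[\ell(\min(r,K))-1]\big), & \kappa(r)&=\epsilon/\ell(r).
\end{align*}
Each weight equals $1$ on $[0,1]$ and is constant on $[K,\infty)$. Moreover,
\begin{equation}\label{weights}
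0\le rm'(r)\le\kappa(r)m(r),\qquad m(2r)\le Cm(r),\qquad r^{1/2}\kappa(r)\text{ is nondecreasing for }r\ge1,
\end{equation}
and $m_*\le m_1$. We define
\[
X_m=\int m(|k|)|\hU|^2dk,\qquad Y_m=\int|k|^2m(|k|)|\hU|^2dk,\qquad\Pi_m=2\int q\big(U,[m(|\nabla|)-m(\infty)]U\big)dx,
\]
and write $X_s,Y_s,X_*,Y_*$ for the corresponding weights. The \emph{flux} $\Pi_m$ makes sense for $U\in L^2$, because $m-m(\infty)$ has compact support. Finally, for $H\in\{1,2,4,\dots\}$ set
\[
f_H=|k||\hU|\,1_{|k|\le\min(K,2H)},\qquad g_H=|\hU|\,1_{H/2<|k|\le2H}.
\]
Then $\sum_Hm(H)\|g_H\|_{L^2}^2\le CX_m$ and $\sum_Hm(H)H^2\|g_H\|_{L^2}^2\le CY_m$.

The proofs rest on three propositions. In each of them $U$ is a Leray-Hopf weak solution.

\begin{proposition}\label{prop:energy}
Let $m$ be one of the above weights. Its cap may be a bounded, nondecreasing Lipschitz function of time. For every starting time $t_0$ and every $t\ge t_0$,
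\[
X_m(t)+2\mu\int_{t_0}^tY_m\,dt'\le X_m(t_0)+\int_{t_0}^t\big(\Pi_m+X_{\pa_tm}\big)dt'.
\]
\end{proposition}

\begin{proposition}\label{prop:flux}
Given $E>0$ and a constant cap $K$, there are an exceptional set $\cZ$ and a number $N_0$ such that the following holds. If $\dist(\bB,\cZ)\ge N_0$ and $\|U_0\|_{L^2}^2\le E$, then for $m\in\{m_*,m_1,m_2\}$ and $0\le t_0\le t$,
\[
\int_{t_0}^t\Pi_m\,dt'\le1+C_0\int_{t_0}^t\sum_H\kappa(H)\ell(H)m(H)H\,\|f_H\|_{L^2}\|g_H\|_{L^2}^2\,dt'.
\]
The constant $C_0$ depends only on $D$.
\end{proposition}

\begin{proposition}\label{prop:cap}
There is $c_0>0$ such that the following holds for every $\bB$. Let $R\ge1$, let $0<T\le c_0R^{-2}$, and let $t_0$ be a starting time.
\begin{enumerate}
\item If $\|U(t_0)\|_{H^2}^2\le R$, then $\|U\|_{H^2}^2\le2R$ on $[t_0,t_0+T]$ and $\int_{t_0}^{t_0+T}\|U\|_{H^3}^2dt\le CR$.
\item If $X_2(t_0)\le R$ for a cap with $\mu K^2T\ge4$, then $\|U\|_{H^2}^2\le2R$ on $[t_0+T/2,t_0+T]$.
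\item If $U$ is bounded in $H^2$ on an open time interval, then it is smooth there.
\end{enumerate}
\end{proposition}

Proposition \ref{prop:flux} is the only place where the mean field is used. It will bound $X_2$ independently of the cap, and Proposition \ref{prop:cap} will then remove the cap. We prove the two theorems first.

\begin{proof}[Proof of Theorems \ref{thm:global} and \ref{thm:weak}]
Let $\|U_0\|_{L^2}^2\le E$, so that $\int_0^\infty\|\nabla U\|_{L^2}^2dt\le E/(2\mu)$. The cap $K$ will be chosen last, and $\bB$ is assumed to satisfy the hypothesis of Proposition \ref{prop:flux} for $E$ and $K$. None of the constants below depends on $K$. Let $t_0$ be a starting time with $\|U(t_0)\|_{H^1}^2\le R_1$.

\smallskip
\noindent$\bullet$ (\textbf{Step 1}: the slowly growing weight) For $m=m_*$ we have $\kappa\ell=\epsilon$. Also $\|f_H\|_{L^2}\le2HE^{1/2}$. Hence the sum in Proposition \ref{prop:flux} is at most $C\epsilon E^{1/2}Y_*$. Fix $\epsilon=\epsilon(E)$ so small that $C_0C\epsilon E^{1/2}\le2\mu$. Proposition \ref{prop:energy} gives
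\[
X_*(t)\le R_1+1\qquad\text{for all }t\ge t_0 .
\]
Since $re^{-\epsilon\ell(r)/2}$ is increasing in $r$, it follows that
\begin{equation}\label{fH}
\|f_H(t)\|_{L^2}\le4(R_1+1)^{1/2}He^{-\epsilon\ell(H)/2}\qquad\text{for all }t\ge t_0 .
\end{equation}

\noindent$\bullet$ (\textbf{Step 2}: Sobolev weights) Let $s\in\{1,2\}$. By \eqref{fH}, the sum in Proposition \ref{prop:flux} is at most
\[
C(R_1+1)^{1/2}\sum_H\ell(H)e^{-\epsilon\ell(H)/2}\,m_s(H)H^2\|g_H\|_{L^2}^2 .
\]
Now $\ell(H)e^{-\epsilon\ell(H)/2}\to0$ as $H\to\infty$. So the terms with $H\ge H_0(E,R_1)$ contribute at most $\mu Y_s/C_0$. The other terms contribute at most $C(E,R_1)\|\nabla U\|_{L^2}^2$, which is integrable in time. Thus, for every starting time $t_1\ge t_0$ and all $t\ge t_1$,
\begin{equation}\label{Xs}
X_s(t)+\mu\int_{t_1}^tY_s\,dt'\le X_s(t_1)+C_1(E,R_1).
\end{equation}

\noindent$\bullet$ (\textbf{Step 3}: Theorem \ref{thm:weak}) We may take $t_0\in(0,\tau/4)$ and $R_1=E+2E/(\mu\tau)$. Apply \eqref{Xs} with $s=1$ and $t_1=t_0$. Since $X_2\le E+Y_1$, there is a starting time $t_1\in(\tau/4,\tau/2)$ with $X_2(t_1)\le C(E,\tau)$. Then \eqref{Xs} with $s=2$ gives
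\[
X_2(t)\le R\quad\text{for all }t\ge\tau/2,\qquad\text{where }R=R(E,\tau)\ge1 .
\]
Put $T=\min(c_0R^{-2},\tau/2)$ and choose $K$ with $\mu K^2T\ge4$. This determines $\cZ$ and $N_0$. Given $t\ge\tau$, apply Proposition \ref{prop:cap}(2) at a starting time in $[t-T,t-T/2]$. We obtain $\|U(t)\|_{H^2}^2\le2R$, and smoothness follows from Proposition \ref{prop:cap}(3).

\smallskip
\noindent$\bullet$ (\textbf{Step 4}: Theorem \ref{thm:global}) Take $t_0=t_1=0$ and $E=R_1=M^2$. Then \eqref{Xs} gives $X_2\le R:=M^2+C_1+1$ for all times. Put $T=c_0R^{-2}$ and choose $K$ as in Step 3. Proposition \ref{prop:cap}(1) on $[0,T]$, and Proposition \ref{prop:cap}(2) afterwards, give $\|U(t)\|_{H^2}^2\le2R$ for all $t\ge0$. By Proposition \ref{prop:cap}, $U$ belongs to $L^2_{loc}([0,\infty);H^3)$ and is smooth for $t>0$. The equation gives $\pa_tU\in L^2_{loc}([0,\infty);H^1)$, so $U\in C([0,\infty);H^2)$.

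This applies to every Leray-Hopf weak solution with data $U_0$. If $U$ and $U+V$ are two of them, then the terms with $\bB$ cancel in the energy estimate for $V$. The Hall term contributes only $-\int((\nabla\times b)\times c)\cdot(\nabla\times c)\,dx$, where $V=(v,c)$. Hence
\[
\frac12\frac d{dt}\|V\|_{L^2}^2+\mu\|\nabla V\|_{L^2}^2\le C\|\nabla U\|_{L^\infty}\|V\|_{L^2}\|V\|_{H^1}.
\]
Since $\nabla U\in L^2_{loc}([0,\infty);L^\infty)$, Gr\"onwall's lemma gives $V=0$.

For existence, project the data and the nonlinear terms onto $|k|\le n$. The resulting solutions are global. They satisfy \eqref{energy} with equality, as well as \eqref{fourier} and \eqref{F}, and their flux is given by the same formula. The proofs of the three propositions use nothing else, so these solutions obey the above bounds uniformly in $n$. A subsequence converges, weakly and locally strongly, to a solution in $L^\infty(0,\infty;H^2)\cap L^2_{loc}([0,\infty);H^3)$. Such a solution satisfies \eqref{energy} with equality.
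\end{proof}

\subsection{The flux as a sum over triads}
Let $(k_1,k_2,k_3)$ be a triad, and let $W_je^{ik_j\cdot x}$, $j=1,2,3$, be divergence-free plane waves. Insert the $j$-th wave as the second argument of $q$, and polarize the first argument at the other two waves. This defines a trilinear form $\theta_j[W_1,W_2,W_3]$. These forms have three properties.
\begin{enumerate}
\item[(a)] $|\theta_j|\le C|k_j|\la|k_j|\ra|W_1||W_2||W_3|$, because all derivatives in $q$ fall on the second argument.
\item[(b)] $\theta_1+\theta_2+\theta_3=0$, because $q(U,U)$ is the divergence of a cubic expression when $U$ is divergence-free.
\item[(c)] $\theta_j=0$ if $k_1,k_2,k_3$ lie on one line through the origin. In that case all velocity and magnetic amplitudes, and those of their curls, are orthogonal to the line, so each term of $q$ vanishes.
\end{enumerate}
The Fourier integral for $\Pi_m$ converges absolutely by (a). Symmetrizing it and using (b), we obtain
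\begin{equation}\label{triadsum}
\Pi_m=c_D\iint\sigma\big[\hU(k_1),\hU(k_2),\hU(k_3)\big]\,dk_1dk_2,\qquad\sigma=\sum_{j=1}^3m(|k_j|)\theta_j,
\end{equation}
where $c_D$ is a normalizing constant.

\begin{lemma}\label{lem:symbol}
Let $r_1\le r_2\le r_3$ be the lengths of the vectors of a triad. The form $\sigma$ vanishes if $r_1\ge K$ or $r_3\le1$. In all cases its norm is at most $C\kappa(r_3)m(r_3)\,r_1r_3$.
\end{lemma}

\begin{proof}
Relabel so that $|k_j|=r_j$. By (b),
\[
\sigma=[m(r_1)-m(r_3)]\theta_1+[m(r_2)-m(r_3)]\theta_2,
\]
which gives the first claim. Let $r_3>1$. For $r\le r_3$, \eqref{weights} yields
\[
m(r_3)-m(r)\le m(r_3)\int_{\la r\ra}^{r_3}\kappa(\rho)\frac{d\rho}\rho\le2\kappa(r_3)m(r_3)\Big(\sqrt{r_3/\la r\ra}-1\Big).
\]
Since $r_2\ge\max(r_3/2,r_3-r_1)$, the last bracket is at most $2r_1/r_3$ for $r=r_2$. For $r=r_1$, its product with $r_1\la r_1\ra$ is at most $r_1r_3$. The claim follows from (a).
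\end{proof}

Consequently, any family of triads with $H<r_3\le2H$ contributes to \eqref{triadsum} at most
\begin{equation}\label{dyadic}
C\kappa(H)m(H)H\iint f_H(k_1)g_H(k_2)g_H(k_3)\,dk_1dk_2,
\end{equation}
where the integral runs over that family, relabeled so that $k_1$ is the shortest vector. By Young's inequality, this integral never exceeds $\|f_H\|_{L^1}\|g_H\|_{L^2}^2$.

\subsection{Proof of Proposition \ref{prop:flux}}
Write $\hU=\sum_\alpha W_\alpha$ and $F=\sum_\alpha F_\alpha$ in the orthogonal eigenspaces of $\mathcal M(k)$. Then \eqref{triadsum} becomes a sum over triads carrying labels $\alpha_1,\alpha_2,\alpha_3$. To each labeled triad we attach
\[
w=\sum_{j=1}^3\Omega_{\alpha_j}(k_j)k_j,\qquad\Phi=\bB\cdot w .
\]
We choose a large power of two $K'$, then $N_1$, and then $N_0$. The labeled triads are divided into three classes.

\smallskip
\noindent$\bullet$ (\textbf{Class 1}: $r_3>K'$) We have $\|f_H\|_{L^1}\le C(K,E)$ and $m\le K^4$. By \eqref{dyadic}, this class contributes at most
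\[
C(K,E)\sum_{H\ge K'}H\|g_H\|_{L^2}^2\le\frac{C(K,E)}{K'}\|\nabla U\|_{L^2}^2 .
\]
We fix $K'$ so that the integral of the right-hand side over $(0,\infty)$ is at most $1/3$. On a torus we also require that the ball $|k|\le K'$ contain two independent wave vectors.

\smallskip
\noindent$\bullet$ (\textbf{Class 2}: $r_3\le K'$ and $|\Phi|>N_1$) Denote the contribution of this class by $\Pi'$. Since $r_2>1/2$ wherever $\sigma\ne0$, Lemma \ref{lem:symbol} gives
\begin{equation}\label{low}
\|\sigma\|\le C(K)\,|k_1||k_2||k_3| .
\end{equation}
Let $J(t)$ be defined like $\Pi'(t)$, with $\sigma$ replaced by $\sigma/(i\Phi)$. Then $|J|\le C(K,K',E)/N_1$. By \eqref{fourier},
\[
\pa_tW_\alpha=i(\bB\cdot k)\Omega_\alpha W_\alpha+F_\alpha .
\]
Hence $J'-\Pi'$ is a sum of three terms like $J$, in each of which one factor $W_\alpha$ is replaced by $F_\alpha$. By \eqref{F}, $F$ is bounded in $L^2(|k|\le K')$ by $C(K',E)$. By \eqref{low}, each of the two remaining factors carries a derivative. Therefore
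\[
|J'-\Pi'|\le\frac{C(K,K',E)}{N_1}\|\nabla U\|_{L^2}^2 .
\]
We fix $N_1$ so large that $|\int_{t_0}^t\Pi'\,dt'|\le1/3$ for all $t_0\le t$.

\smallskip
\noindent$\bullet$ (\textbf{Class 3}: $r_3\le K'$ and $|\Phi|\le N_1$) Here we distinguish the two kinds of domain.

\smallskip
\noindent$\diamond$ (The whole space) Fix a unit vector $e\in\R^d$ and three labels. The function $e\cdot w$ is real-analytic on the connected set of pairs $(k_1,k_2)$ with $k_1,k_2,k_3\neq0$. It does not vanish identically. Indeed, take $k_1=k_2=re$ with $r$ large. Then $\Omega_{\alpha_1}(k_1)+\Omega_{\alpha_2}(k_2)$ is zero or asymptotic to $\pm2r$, $\pm r$ or $\pm2/r$, whereas $2\Omega_{\alpha_3}(k_3)$ is asymptotic to $\pm4r$ or $\pm1/r$. So the zero set of $e\cdot w$ has measure zero.

The component of $\bB$ in $\R^d$ has length $\dist(\bB,\cZ)$. By rotation invariance, the measure of the set $\mathcal S$ of pairs $(k_1,k_2)$ occurring in Class 3 therefore tends to zero as $\dist(\bB,\cZ)\to\infty$, uniformly in the direction of $\bB$. H\"older's and Young's inequalities give
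\[
\iint_{\mathcal S}|h_1(k_1)h_2(k_2)h_3(k_3)|\,dk_1dk_2\le|\mathcal S|^{1/4}\|h_1\|_{L^2}\|h_2\|_{L^2}\|h_3\|_{L^2}.
\]
By \eqref{low}, Class 3 contributes at most $C(K,K',E)|\mathcal S|^{1/4}\|\nabla U\|_{L^2}^2$. The time integral of this bound is at most $1/3$ if $N_0$ is large.

\smallskip
\noindent$\diamond$ (A torus) Let $\cZ$ be the union of the lines $\{k,k'\}^\perp\subset\R^3$, over all pairs of independent wave vectors of length at most $K'$. For $d=2$ this is the $x_3$-axis. For $d=3$ each of these lines is spanned by a period. So $\cZ$ is an exceptional set.

The vectors $w$ of all labeled triads with $r_3\le K'$ form a finite set that does not depend on $\bB$. Let $\mathcal W$ be the subset of those with $|\bB\cdot w|\le N_1$. There are finitely many possible subsets, so
\[
\dist(\bB,\mathcal W^\perp)\le C(K')N_1 .
\]
Take $N_0>C(K')N_1$. Then $\mathcal W^\perp$ is not contained in $\cZ$, and we can choose a unit vector $e\in\mathcal W^\perp\setminus\cZ$.

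Every triad of Class 3 is exactly resonant for this $e$. Those lying in $e^\perp$ are collinear, because $e\notin\cZ$, and so they contribute nothing by (c). To the others we apply \eqref{dyadic} and Theorem \ref{thm:triads}, taking for $S$ the set of nonzero wave vectors of length at most $2H$. Since $\sqrt{\log(2|S|)}\le C\ell(H)$ whenever $S$ is nonempty, they contribute at most
\[
C_0\sum_H\kappa(H)\ell(H)m(H)H\|f_H\|_{L^2}\|g_H\|_{L^2}^2 .
\]
The constant in Theorem \ref{thm:triads} does not depend on $e$, so $C_0$ depends only on $D$. Adding the three classes finishes the proof. \qed

\subsection{Proof of Proposition \ref{prop:cap}}
As $d\le3$, the Cauchy-Schwarz inequality gives
\[
\|f_H\|_{L^1}\le X_2^{1/2}\Big(\int_{|k|\le2H}|k|^2\la|k|\ra^{-4}dk\Big)^{1/2}\le CX_2^{1/2}H^{1/2}.
\]
Summing \eqref{dyadic} over all triads, we find for every $s$ and every cap that
\begin{equation}\label{general}
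|\Pi_{m_s}|\le C_sX_2^{1/2}\sum_Hm_s(H)H^{3/2}\|g_H\|_{L^2}^2\le C_sX_2^{1/2}X_s^{1/4}Y_s^{3/4}\le\frac\mu2Y_s+C_sX_2^2X_s .
\end{equation}

To prove (2), take $n>K$ and let the cap move:
\[
K(t)=\min\Big\{\big(K^{-2}-\tfrac\mu2(t-t_0)\big)_+^{-1/2},\,n\Big\}.
\]
Then $K(t)=n$ for $t\ge t_0+T/2$. Also $0\le\frac d{dt}K(t)\le\frac\mu4K(t)^3$, so that
\[
\pa_tm_2\le\mu K(t)^6\,1_{r>K(t)}\le\mu r^2m_2 .
\]
Proposition \ref{prop:energy} and \eqref{general} now give
\begin{equation}\label{ode}
X_2(t)+\frac\mu2\int_{t_0}^tY_2\,dt'\le R+C\int_{t_0}^tX_2^3\,dt'.
\end{equation}
The function $X_2$ is bounded for each $n$. Hence, if $c_0$ is small, the right-hand side of \eqref{ode} is at most $2R$ on $[t_0,t_0+T]$. Letting $n\to\infty$ proves (2). Part (1) follows from \eqref{ode} with a constant cap tending to infinity.

For (3), $X_2$ is bounded on the interval independently of the cap. Suppose that $U\in L^2_{loc}H^s$ on the interval. Almost every time in it is then a starting time at which $U\in H^s$. Apply Proposition \ref{prop:energy}, \eqref{general} and Gr\"onwall's lemma from such a time, and let $K\to\infty$. This gives $U\in L^\infty_{loc}H^s\cap L^2_{loc}H^{s+1}$. We conclude by induction on $s$, and obtain the time derivatives from the equation. \qed

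\section{Counting resonant triads}\label{sec:triads}

This section proves Theorem \ref{thm:triads}. Choose orthonormal coordinates $k=(x,y)\in\R\times\R^2$ with $x=e\cdot k$. For points $P=(x,y,\omega)\in\C\times\C^2\times\C$, define
\[
G(P)=(\omega^2-x^2)^2-x^2\omega^2(x^2+y\cdot y),\qquad\Sigma=\{P:G(P)=0\}.
\]
Then $\Sigma=-\Sigma$, and
\begin{equation}\label{key}
\text{on }\Sigma,\qquad x=0\iff\omega=0 .
\end{equation}
Let $\Sigma^*$ be the set of real points of $\Sigma$ with $x\ne0$. On $\Sigma^*$ the equation $G=0$ reads
\begin{equation}\label{sigma}
x^2+|y|^2=\Big(\frac\omega x-\frac x\omega\Big)^2 .
\end{equation}
By \eqref{disp}, $\Sigma^*$ consists exactly of the points $P_\alpha(k)=(k,x\Omega_\alpha(k))$ with $x\neq0$. We need two propositions.

\begin{proposition}[Tidor and Yu \cite{TY}]\label{prop:TY}
Let $\mathcal E\subset\R^3\times\R^3$ be semialgebraic, and let $n_0\in\mathbb N$. Suppose that $\mathcal E$ contains no product $A_0\times A_0'$ with $|A_0|=|A_0'|=n_0$. Then
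\[
|\mathcal E\cap(S\times S')|\le Cn^{3/2}
\]
for all sets $S,S'\subset\R^3$ with at most $n$ points each. The constant depends only on $n_0$ and on the number and degrees of the polynomials defining $\mathcal E$.
\end{proposition}

This is the case $d=3$ of their bound $O(n^{2d/(d+1)})$ for semialgebraic graphs without large complete bipartite subgraphs. For point sets in a plane, which is all that two-dimensional tori require, it already follows from \cite[Theorem 1.1]{FPSSZ}.

\begin{proposition}\label{prop:free}
There is an absolute constant $n_0$ with the following property. Let $A_0,A_0'\subset\Sigma^*$ be finite sets such that $P+P'\in\Sigma^*$ for all $P\in A_0$ and $P'\in A_0'$. Then $\min(|A_0|,|A_0'|)<n_0$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:triads}]
Since $x_1+x_2+x_3=0$, at most one $x_j$ vanishes on a triad of $\mathcal R$.

\smallskip
\noindent$\bullet$ (\textbf{Case 1}: one $x_j$ vanishes) Say $x_3=0$, so that $x_2=-x_1\ne0$. Resonance means $\Omega_{\alpha_1}(k_1)=\Omega_{\alpha_2}(k_2)$. By \eqref{disp} this forces $|y_1|=|y_2|$. Group the triads according to $(x_1,|y_1|)$. Within a group, $k_1$ lies on a circle $\gamma$ and $k_2$ lies on $-\gamma$. The nonzero vector $k_3$ determines $(k_1,k_2)$ up to two choices. By Cauchy-Schwarz, the group contributes at most
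\[
\sqrt2\,\|f_1\|_{\ell^2(S\cap\gamma)}\|f_2\|_{\ell^2(S\cap(-\gamma))}\|f_3\|_{\ell^2}.
\]
The circles $\gamma$ are disjoint, so a second use of Cauchy-Schwarz bounds the total by $\sqrt2\prod_j\|f_j\|_{\ell^2}$.

\smallskip
\noindent$\bullet$ (\textbf{Case 2}: no $x_j$ vanishes) For two labels $\alpha,\beta$, consider the fixed semialgebraic set
\[
\mathcal E_{\alpha\beta}=\{(k,k'):\ xx'\neq0,\ P_\alpha(k)+P_\beta(k')\in\Sigma^*\}.
\]
Any two vectors of a triad in the present case form a pair in some $\mathcal E_{\alpha\beta}$, and they determine the third vector. By Proposition \ref{prop:free}, Proposition \ref{prop:TY} applies to each $\mathcal E_{\alpha\beta}$.

Order $S$ by decreasing values of $f_j$, and let $S_{j,i}$ consist of the points with rank in $[2^i,2^{i+1})$. Here $0\le i\le\log_2n$. The numbers $a_{j,i}=2^{i/2}\max_{S_{j,i}}f_j$ satisfy $\sum_ia_{j,i}^2\le3\|f_j\|_{\ell^2}^2$.

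Let $i_1\le i_2\le i_3$. Divide $S_{2,i_2}$ into $2^{i_2-i_1}$ parts with at most $2^{i_1}$ points each. Proposition \ref{prop:TY} shows that $S_{1,i_1}\times S_{2,i_2}\times S_{3,i_3}$ contains at most $C2^{i_2-i_1}2^{3i_1/2}$ of our triads. These blocks therefore contribute at most
\[
C\sum_{i_1\le i_2\le i_3}2^{-(i_3-i_2)/2}a_{1,i_1}a_{2,i_2}a_{3,i_3}\le C\Big(\sum_ia_{1,i}\Big)\|f_2\|_{\ell^2}\|f_3\|_{\ell^2}\le C\sqrt{\log(2n)}\prod_j\|f_j\|_{\ell^2}.
\]
The other orderings of $i_1,i_2,i_3$ are symmetric.
\end{proof}

\subsection{Proof of Proposition \ref{prop:free}}
We use standard facts of real algebraic geometry, for which see \cite{BCR}. Enlarge the given sets to
\[
A'=\{P'\in\Sigma^*:G(P+P')=0\text{ for all }P\in A_0\},\qquad A=\{P\in\Sigma^*:G(P+P')=0\text{ for all }P'\in A'\}.
\]
Then $A_0\subset A$, $A_0'\subset A'$ and $A+A'\subset\Sigma$. Each of $A,A'$ is cut out of $\{x\neq0\}\subset\R^4$ by polynomials of degree at most six. By the Milnor-Thom bound, each has fewer than $n_0$ connected components, for an absolute constant $n_0$.

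Suppose that $|A_0|,|A_0'|\ge n_0$. Then some point of $A_0$ is not isolated in $A$, and some point of $A_0'$ is not isolated in $A'$. The curve selection lemma gives nonconstant, real-analytic, semialgebraic arcs $\gamma\subset A$ and $\gamma'\subset A'$ as close to these points as we wish. In particular, we may assume that
\[
x+x'\ne0\quad\text{on }\gamma\times\gamma'.
\]
Here and below, primes refer to points of the second curve, and dots denote derivatives. The Zariski closures $\Gamma,\Gamma'$ of the arcs are irreducible complex curves, and $\Gamma+\Gamma'\subset\Sigma$. A nonconstant coordinate on such a curve takes all but finitely many complex values. We pass to subarcs when needed, and we reach a contradiction in each of three cases. Up to exchanging the curves, these cases are exhaustive.

\smallskip
\noindent$\bullet$ (\textbf{Case 1}: $x$ and $x'$ are both nonconstant) By \eqref{key}, $x+x'=0$ implies $\omega+\omega'=0$ on $\Gamma\times\Gamma'$. So $\omega$ takes a single value on a generic fiber of $x$ in $\Gamma$. Hence $\omega=h(x)$ for a real rational function $h$, and $\omega'=-h(-x')$. The converse implication in \eqref{key} shows that $h$ is injective outside a finite set. Thus $h$ has degree one.

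Suppose first that $h$ is affine. Then $(\omega+\omega')/(x+x')$ is constant. By \eqref{sigma}, $|k+k'|$ is constant on $\gamma\times\gamma'$. Differentiating along both arcs gives $\dot k\cdot\dot k'=0$. So the tangent vectors of the two arcs span orthogonal nonzero subspaces of $\R^3$, and one of the arcs projects to a straight segment in $k$-space. The distance to a point is not constant along a segment, which is a contradiction.

Otherwise $h(x)=a+\beta/(x-x_0)$ with $\beta\ne0$. Parametrize the arcs by $s=x-x_0$ and $t=-x'-x_0$. Then $x+x'=s-t$ and $(\omega+\omega')/(x+x')=-\beta/(st)$, so \eqref{sigma} becomes
\[
|y(s)+y'(t)|^2=\beta^2(st)^{-2}+\beta^{-2}(st)^2-2-(s-t)^2 .
\]
Applying $\pa_s\pa_t$, we get
\[
\dot y(s)\cdot\dot y'(t)=2\beta^2s^{-3}t^{-3}+2\beta^{-2}st+1 .
\]
The kernel on the right has rank three. The one on the left has rank at most two, because $y\in\R^2$. This is again a contradiction.

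\smallskip
\noindent$\bullet$ (\textbf{Case 2}: $x'$ and $\omega'$ are both constant) By \eqref{sigma}, $y'$ runs over an arc of a circle centered at the origin. For fixed $P\in\gamma$, \eqref{sigma} also shows that $|y+y'|$ is constant along this arc. Hence $y=0$ on $\gamma$. It follows that, for one choice of sign, $\Gamma$ contains all the points
\[
x=\pm(\Omega-\Omega^{-1}),\qquad y=0,\qquad\omega=x\Omega,\qquad\Omega\in\C\setminus\{0\}.
\]
The equation $x=-x'$ has two distinct real solutions $\Omega$. Since $x'\neq0$, they give two different values of $\omega$. But \eqref{key} requires $\omega=-\omega'$ for both.

\smallskip
\noindent$\bullet$ (\textbf{Case 3}: $x'$ is constant and $\omega'$ is not) Let $P\in\gamma$. Since $x+x'\ne0$, \eqref{key} shows that $\omega'$ omits the value $-\omega(P)$ on $\Gamma'$. Only finitely many values are omitted, so $\omega$ is constant on $\gamma$. If $x$ is constant as well, we are in Case 2 with the curves exchanged. Otherwise, parametrize $\gamma$ by $s=x+x'$ and $\gamma'$ by $t=\omega+\omega'$. Then \eqref{sigma} becomes
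\begin{equation}\label{case3}
|y(s)+y'(t)|^2=t^2s^{-2}+s^2t^{-2}-2-s^2,
\end{equation}
and therefore
\[
\dot y(s)\cdot\dot y'(t)=-2ts^{-3}-2st^{-3}.
\]
This kernel has rank two, so the vectors $\dot y(s)$ span $\R^2$. Solving for $\dot y'(t)$ with two values of $s$ gives $\dot y'(t)=p_1t+p_2t^{-3}$, where $p_1,p_2\in\R^2$ and $p_1\ne0$. For fixed $s$, the left-hand side of \eqref{case3} is then a Laurent polynomial in $t$ with leading term $|p_1|^2t^4/4$. The right-hand side has no such term. This last contradiction proves the proposition. \qed

\appendix
\section{Proof of Proposition \ref{prop:energy}}\label{app}

The idea is to subtract an exact balance for the low frequencies from the energy inequality. For a weight $m$, put
\[
\mathcal D_m=\int|k|^2m(|k|)\big(\nu|\widehat u|^2+\eta|\widehat b|^2\big)dk,
\]
and let $\mathcal D$ denote the same quantity for the constant weight $1$. Write $a(t)=m(t,\infty)$ and $\widetilde m=a-m$. Then $a$ is nondecreasing and Lipschitz, and $\widetilde m$ is supported in a fixed ball.

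The products of components of $U$ lie in $L^\infty(0,\infty;L^1)$. By the weak formulation, the restriction of $\hU$ to any ball is therefore Lipschitz in time with values in $L^2$, and it satisfies \eqref{fourier}. As $\mathcal M(k)$ is Hermitian, the mean field drops out of the balance for $X_{\widetilde m}$:
\begin{equation}\label{lowbalance}
\frac d{dt}X_{\widetilde m}+2\mathcal D_{\widetilde m}=-\Pi_m+X_{\pa_t\widetilde m}\qquad\text{for almost every }t .
\end{equation}

Next, let $Z(t)=\|U(t)\|_{L^2}^2+2\int_{t_0}^t\mathcal D\,dt'$. By \eqref{energy}, $Z(t)\le Z(t')$ for $t'=t_0$ and for almost every $t'\in(t_0,t)$. Since $a'\ge0$,
\[
a(t)Z(t)=a(t_0)Z(t)+\int_{t_0}^ta'(t')Z(t)\,dt'\le a(t_0)Z(t_0)+\int_{t_0}^ta'(t')Z(t')\,dt'.
\]
An integration by parts turns this into
\[
a(t)\|U(t)\|_{L^2}^2+2\int_{t_0}^ta\,\mathcal D\,dt'\le a(t_0)\|U(t_0)\|_{L^2}^2+\int_{t_0}^ta'\|U\|_{L^2}^2\,dt'.
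\]
Subtracting the integral of \eqref{lowbalance} and using $\mathcal D_m\ge\mu Y_m$ gives the proposition. \qed

\end{document}
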